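\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}\newcommand{\A}{\mathbb A}
\newcommand{\U}{\mathrm U}\newcommand{\GL}{\mathrm{GL}}
\newcommand{\T}{\mathcal T}\newcommand{\p}{\mathfrak p}

\title{Exceptional Hodge classes on arithmetic quotients of complex balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bergeron, Millson and Moeglin proved the Hodge conjecture for compact unitary Shimura varieties uniformized by the $p$-ball, in codimensions outside $]p/3,2p/3[$. Their cycles come from special subvarieties and divisors. We show that such cycles fail to span in every codimension inside $](p+1)/3,(2p-1)/3[$. Each commensurability class carries non-zero rational Hodge classes, Tate for every $\ell$, which are orthogonal to all products of divisors on special subvarieties and to all classes pulled back from abelian varieties, in every congruence cover. The first examples live on fourfolds. They arise from Hecke characters whose $L$-function vanishes at the centre. We also prove Poincar\'e duality and hard Lefschetz, in all degrees, for the ring generated by $H^1$ and for the ring of special cycles. We do not know whether the new classes are algebraic.
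\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Let $F\neq\Q$ be a totally real field with a distinguished real place $v_1$, and let $E/F$ be a CM extension. We call a Hermitian space $V$ over $E$ \emph{standard} if it has signature $(p,1)$ at $v_1$, for some $p\ge0$, and is positive definite at the other real places. Put $G=\U(V)$ and let $X$ be the ball of negative lines in $V_{v_1}$. For a neat compact open subgroup $K\subset G(\A_f)$ the variety
$$S_K(V)=G(F)\backslash X\times G(\A_f)/K$$
is smooth and projective of dimension $p$. Its components $S=\Gamma\backslash X$ are the \emph{congruence quotients} attached to $V$.

A standard subspace $V'\subset V$ and an element of $G(\A_f)$ give finite maps $\iota:S'\to S$, where $S'$ is attached to $V'$. We call these maps \emph{special}. The case $V'=V$ is allowed, so congruence covers are special maps.

\subsection{}
We say that a cohomology class on $S$ is \emph{elementary} if it is a linear combination of classes $\iota_*x$, where $\iota:S'\to S$ is special and $x$ is a cup product of divisor classes and of classes of degree one on $S'$. Special cycles are elementary. So are their intersections with arbitrary divisors, and all classes pulled back from abelian varieties, on $S$ or through a congruence cover. We say that a non-zero class is \emph{exceptional} if its intersection number with every elementary class is zero.

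In \cite{BMM} the Hodge conjecture is proved for $S$ in codimension $j\notin\,]p/3,2p/3[$ by showing that all Hodge classes are then elementary. One may hope that this range reflects only the automorphic method, and that elementary cycles always suffice. They do not.

\begin{thm}\label{main}
Let $V$ be a standard space of dimension $p+1$ and let $j$ be an integer with
$$\frac{p+1}{3}<j<\frac{2p-1}{3}.$$
Then there are a congruence quotient $S$ attached to $V$ and a class $c\in H^{2j}(S,\Q)$ such that:
\begin{enumerate}
\item $c$ is a Hodge class, and a Tate class for every prime $\ell$;
\item $c$ is exceptional. In particular it is not elementary on any congruence cover of $S$.
\end{enumerate}
\end{thm}

\noindent{\it Remarks.} 1. The first case is $p=4$, $j=2$. Together with \cite{BMM}, the theorem decides whether Hodge classes are elementary in all codimensions except those with $3j=p+1$ or $3j=2p-1$.

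2. The theorem neither proves nor disproves the Hodge conjecture in the middle range. It shows that a proof must produce subvarieties of a new kind. For $p\geq2$ the Albanese variety of $S$ has complex multiplication \cite{Liu}, so the Hodge conjecture for CM abelian varieties, announced in \cite{OAI}, accounts for the Hodge classes that come from it. The class $c$ is orthogonal to all of these.

\medskip
In the middle dimension one may allow all totally geodesic subvarieties.

\begin{cor}\label{cor}
For every even $p\ge4$ and every $V$, some congruence quotient carries a non-zero Hodge class in $H^p(S,\Q)$ which is orthogonal to every product of divisors on every closed totally geodesic complex subvariety of every congruence cover.
\end{cor}

\subsection{A general theorem}
Let $\epsilon_{E/F}$ be the quadratic character attached to $E/F$. We fix a CM type in \S\ref{not}. A Hecke character of $E$ has \emph{type $t$} if it equals $(z/|z|)^t$ at each infinite place and restricts to $\epsilon_{E/F}^t$ on $\A^\times$. Such a character is unitary, and we normalize its $L$-function to have centre $\frac12$. Theorem \ref{main} is obtained by restriction from the following result.

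\begin{thm}\label{general}
Let $k\ge2$, let $V$ be standard of dimension $3k-1$, and let $\alpha$ be a Hecke character of type $1-2k$ with $L(\frac12,\alpha)=0$. Then $G$ has an automorphic representation $\pi$ which contributes to $H^{k,k}$ and has parameter
$$\Psi=(\mu\boxtimes R_k)\boxplus(\chi\boxtimes R_{k-1})\boxplus(\nu\boxtimes R_k),\qquad \chi\mu^{-1}=\alpha,$$
where $\mu,\chi,\nu$ have types $2k-1$, $0$, $1-2k$. The non-zero classes of degree $2k$ coming from $\pi$ are exceptional, and the rational Hecke summand of $H^{2k}$ which contains them consists of Hodge classes that are Tate for every $\ell$.
\end{thm}

Here $R_n$ is the $n$-dimensional irreducible representation of $\mathrm{SL}_2(\C)$. The character $\alpha$ corresponds to a CM Hilbert modular form of parallel weight $2k$. Thus each such form of weight $4$ with vanishing central value gives exceptional Hodge classes on fourfolds.

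The proof needs a structural result valid in all degrees. Put $H^\bullet(V)=\varinjlim_KH^\bullet(S_K(V),\C)$.

\begin{thm}\label{lef}
Let $p\ge2$. The subalgebra of $H^\bullet(V)$ generated by $H^0$ and $H^1$ contains the Lefschetz components of each of its elements. At each level it therefore satisfies hard Lefschetz and Poincar\'e duality. The same holds for the ring of special cycles of \cite[\S8]{BMM}.
\end{thm}

\subsection{Earlier work}
For orthogonal groups, Bergeron, Millson and Moeglin conjectured in \cite{BMM2} that special cycles stop spanning the cohomology outside their range, and gave evidence for this. Theorem \ref{main} is a ball quotient counterpart of that conjecture. It is stronger in that it concerns rational Hodge classes and allows non-special divisors.

That a central zero can annihilate a theta lift is classical; for non-tempered representations of $\U(3)$ see Gelbart and Rogawski \cite{GR}. Ichino and Prasanna \cite{IP} used theta lifts to construct Hodge classes of unknown algebraicity on products of quaternionic Shimura varieties. Stover \cite{St} deduced from \cite{BMM} that the cohomology of degree $<(p+1)/2$ is virtually generated by $H^1$. For orthogonal groups, Kudla \cite{K2} divides the ring of special cycles by the radical of the intersection pairing. Theorem \ref{lef} says that this radical is zero for ball quotients.

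\subsection{Organisation of the paper}
The proof has four steps.

The first step (Section \ref{s4}) identifies the elementary classes with the classes of theta series built from the cocycles of \cite{BMM}. This is the only place where Arthur's classification enters, through the results of \cite{BMM} on $H^1$ and $H^{1,1}$.

The second step (Section \ref{s5}) proves Theorem \ref{lef}. It shows that a primitive class is exceptional as soon as it is orthogonal to the theta classes of its own degree.

The third step (Section \ref{s6}) constructs $\pi$ by two successive theta lifts of a trivial representation, using the local results of Part 1. The block $\chi\boxtimes R_{k-1}$ ought to give the standard $L$-function of $\pi$ the pole which detects theta classes of degree $2k$. The longer block $\mu\boxtimes R_k$ contributes the factor $L(\frac12,\alpha)$, which cancels that pole.

The last step (Section \ref{s7}) uses the congruence relation and purity to show that only $\chi$ contributes to the Galois action in even degree. This gives the Hodge and Tate properties.

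\part{Local computations}

\section{Real unitary groups}

\subsection{Notations}\label{not}
Fix a non-trivial character $\psi$ of $\A/F$ and a purely imaginary element $\delta\in E^\times$. Two Hermitian spaces $V',V$ give a dual pair $G'\times G=\U(V')\times\U(V)$ in $\mathrm{Sp}(V\otimes_E\delta V')$. Unitary Hecke characters $\alpha,\beta$ restricting to $\epsilon_{E/F}^{\dim V}$ and $\epsilon_{E/F}^{\dim V'}$ determine a Weil representation $\omega$ of $G'\times G$. We use the conventions of \cite{GI}: $\alpha$ normalizes the action of $G'$ and $\beta$ that of $G$.

At each real place we identify $E_v$ with $\C$ in such a way that the Fock model of a positive definite pair is $\mathrm{Sym}(V'\otimes V)$. This is our CM type. Changing the sign of $\delta$ if necessary, it contains the embedding which defines $X$. If $\alpha_v=(z/|z|)^t$ and $\beta_v=(z/|z|)^{t'}$, then $\omega_v$ is the oscillator representation twisted by $\det^{t/2}\otimes\det^{t'/2}$.

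\subsection{Cohomological representations}\label{coh}
For $a,b\ge 0$ with $a+b\le p$, let $A(a,b)$ be the irreducible unitary representation of $\U(p,1)$ which has the infinitesimal character of the trivial representation and contains the $\U(p)\times\U(1)$-type
$$V(a,b)=(1^a,0^{p-a-b},(-1)^b;\,b-a).$$
These properties characterize it. Its primitive cohomology lies in degree $a+b$, and has bidegree $(k,k)$ if $a=b=k$. The complex conjugate of $A(a,b)$ is $A(b,a)$, and $A(a,0)$ is a lowest weight module with lowest type $V(a,0)$. See \cite[VI.4]{BW}.

\subsection{Exponents}\label{exp}
Over any local field, we say that an irreducible representation of a unitary group has \emph{exponents at most $e$} if the exponents of its standard module are bounded by $e$ in absolute value. Its doubling zeta integrals, formed with a unitary character and holomorphic sections, then converge absolutely for $\mathrm{Re}(s)>e-\frac12$. This follows from the usual estimate of matrix coefficients, as in the tempered case $e=0$ treated in \cite{Ya}. The representation $A(a,b)$ has exponents at most $(p-a-b)/2$.

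\begin{lem}\label{arch}
Let $G'=\U(p',1)$ and $G=\U(p,1)$ with $p=p'+k$, $k\geq1$, and let $0\le a\le p'$. Twist the oscillator representation by $\det^{-(p+1)/2}\otimes\det^{-(p'+1)/2}$. Then there are a vector $\phi$ in the $V(a,k)$-isotypic part of the Fock space and a vector $f$ in the representation $A(a,0)$ of $G'$ such that the function
$$g\longmapsto\langle\omega(g)\phi,\phi\rangle\,\overline{\langle gf,f\rangle}\qquad(g\in G')$$
is non-negative and not identically zero.
\end{lem}

\begin{proof}
We use the untwisted representation and replace $A(a,0)$ by $\pi'=A(a,0)\otimes\det^{(p+1)/2}$. On $G'$ the oscillator representation is $\omega_+^{\otimes p}\otimes\overline{\omega_+}$. Here $\omega_+$ acts on $\C[z_1,\dots,z_{p'},w]$, the vacuum has weight $(\frac12,\dots,\frac12;-\frac12)$, and the raising operators are the $z_iw$.

By \cite{KV}, the harmonic polynomials in the $z$-variables of $\omega_+^{\otimes p}$ include a joint highest weight vector $\phi_1$ attached to the partition $(2^a,1^{p'-a})$. It generates a unitary lowest weight module of $G'$ with lowest type
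\begin{equation}\label{type}
(2^a,1^{p'-a};0)+(\tfrac p2,\dots,\tfrac p2;-\tfrac p2).
\end{equation}
Put $\phi_2=w^{p-a}$, and let $f$ be a highest weight vector in the lowest type of $\pi'$. The vector $f\otimes\phi_2\in\pi'\otimes\omega_+$ is killed by the lowering operators. It is a highest weight vector for the maximal compact subgroup, of weight
$$(1^a,0^{p'-a};-a)+(\tfrac{p+1}2,\dots,\tfrac{p+1}2)+(\tfrac12,\dots,\tfrac12;a-p-\tfrac12),$$
which equals \eqref{type}. Hence $\phi_1$ and $f\otimes\phi_2$ generate isomorphic irreducible modules, and their diagonal matrix coefficients are positive multiples of each other. For $\phi=\phi_1\otimes\overline{\phi_2}$, the function in the statement is therefore a positive multiple of $|\langle g\phi_1,\phi_1\rangle|^2$.

Under $\U(p)\times\U(1)\subset G$ the vector $\phi$ has highest weight
$$(2^a,1^{p'-a},0^k;\,p-a)+(\tfrac{p'-1}2,\dots,\tfrac{p'-1}2;-\tfrac{p'-1}2).$$
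After twisting by $\det^{-(p'+1)/2}$ this is $V(a,k)$.
\end{proof}

\section{Unitary groups over non-Archimedean fields}

\subsection{Gamma factors}
Let $v$ be a finite place which is not split in $E$; we omit it from the notation. For an irreducible representation $\pi$ and a unitary character $\xi$ of $E^\times$, let $\gamma(s,\pi\times\xi)$ be the doubling gamma factor \cite{LR}. Only its zeros and poles will matter. We use two facts.

First, it is multiplicative in the cuspidal support. The supercuspidal representation of the unitary factor contributes no zero with $\mathrm{Re}(s)>0$ \cite{Ya}. Supercuspidal representations of $\GL_r$, $r>1$, contribute no zeros or poles. Each character in the support, and also its conjugate dual, contributes an abelian factor. If we write such a character as $\lambda|\cdot|^{-a}$ with $\lambda$ unitary and $a$ real, that factor is $\gamma(s-a,\lambda\xi)$. It has a real zero or pole only if $\lambda\xi=1$, namely a zero at $a$ and a pole at $a+1$.

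Second, if $\pi$ on $G$ is the theta lift of $\pi'$ on $G'$ and $l=\dim V-\dim V'\ge0$, then by \cite[Theorem 11.5]{GI}, up to a factor without zeros or poles,
\begin{equation}\label{gam}
\gamma(s,\pi\times\xi\beta^{-1})=\gamma(s,\pi'\times\xi\alpha^{-1})\prod_{i=1}^l\gamma(s+\tfrac{l+1}2-i,\xi).
\end{equation}
For $\xi=1$ and $l>0$, the last product has just one real pole, at $\frac{1+l}2$, and just one real zero, at $\frac{1-l}2$.

\begin{lem}\label{pole}
Let $e\ge0$ and suppose that $\gamma(s,\pi\times\xi)$ has no real pole $>e+1$. Then no character $\xi^{-1}|\cdot|^{-a}$ with $a>e$ occurs in the cuspidal support of $\pi$ or among its conjugate duals, and $\gamma(s,\pi\times\xi)$ has no real zero $>e$.
\end{lem}

\begin{proof}
If such characters occur, take $a$ maximal. No factor vanishes at $a+1$, so the pole there survives, a contradiction. The assertion on zeros follows.
\end{proof}

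\subsection{}
Let $\lambda_i$ be unitary characters. We say that $\pi$ \emph{has parameter} $\Psi=\boxplus_i\,\lambda_i\boxtimes R_{n_i}$ if the general linear factors of its cuspidal support are all characters and, for every $\xi$, $\gamma(s,\pi\times\xi)$ has the same zeros and poles as
$$\prod_i\prod_{t=1}^{n_i}\gamma(s+\tfrac{n_i+1}2-t,\lambda_i\xi).$$
The trivial representation of $\U(n)$ has parameter $1\boxtimes R_n$.

\begin{prop}\label{padic}
Let $\pi'$ have parameter $\Psi'=\boxplus_i\,\lambda_i\boxtimes R_{n_i}$, with all $n_i\le k=\dim V-\dim V'$.
\begin{enumerate}
\item If the theta lift of $\pi'$ to $G$ is non-zero, it has parameter
\begin{equation}\label{par}
(\Psi'\otimes\alpha^{-1}\beta)\boxplus(\beta\boxtimes R_k)
\end{equation}
and exponents at most $(k-1)/2$.
\item If $\alpha\ne\lambda_i$ for all $i$, then the lift is non-zero.
\end{enumerate}
\end{prop}

\begin{proof}
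(1) The parameter is given by Kudla's theorem on cuspidal supports \cite{K1,MVW} and \eqref{gam}. The gamma factors of the lift thus have no real pole $>(k+1)/2$. By Lemma \ref{pole}, applied to all $\xi$, the exponents in its cuspidal support are at most $(k-1)/2$ in absolute value. The exponents of the standard module are averages of these.

(2) Suppose that the lift vanishes. By the conservation relation \cite{SZ}, $\pi'$ has a non-zero lift $\sigma$ to a space in the other Witt tower, of dimension $\dim V'-l$ with $l\ge k$. By hypothesis $\gamma(s,\pi'\times\alpha^{-1})$ has no real zero or pole. Apply \eqref{gam} to $\sigma$ and $\pi'$. We find that $\gamma(s,\sigma\times\beta^{-1})$ vanishes at $(1+l)/2$, and that its only real pole is $(1-l)/2\le0$. This contradicts Lemma \ref{pole} with $e=0$.
\end{proof}

\noindent{\it Remark.} At a split place the lift to the larger group is always non-zero, and its cuspidal support is given by \eqref{par} \cite{Mi}. So the bound on exponents holds there too. At unramified places \eqref{par} describes the Satake parameter.

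\part{The geometry of Shimura varieties}

\section{Theta classes}\label{s4}

\subsection{The cocycles}\label{coc}
Let $V$ be standard with $p\ge1$. Let $W$ be any Hermitian space, of signature $(a_v,b_v)$ at the real place $v$, and write $(a,b)$ for its signature at $v_1$. We require that $\beta_v=(z/|z|)^{b_v-a_v}$ at each real place. Then at $v\ne v_1$ the vacuum vector is invariant under $G(F_v)$.

At $v_1$, the decomposition $V=V_+\oplus V_-$ splits the polynomial Fock space as $\mathcal P=\mathcal P_+\otimes\mathcal P_-$. Write $\deg_\pm$ for the two degrees and $\p'^{\pm}$ for the raising and lowering operators of $\U(a,b)$. A suitable central element $Z$ of the complexified Lie algebra of $\U(a)\times\U(b)$ acts on $\mathcal P$ as $\deg_+-\deg_-$ plus a constant, and $\p'^\pm$ has $Z$-weight $\pm2$.

Let $\varphi_W$ be the $\mathcal P$-valued cocycle of bidegree $(b,a)$ denoted $\psi_{b,a}$ in \cite[\S5]{BMM}. We use the following properties.
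\begin{enumerate}
\item[(C1)] Its values lie in $\mathcal P_+$, are homogeneous of degree $a+b$, and transform by a character of $\U(a)\times\U(b)$. If $a+b\le p$, it is non-zero on the primitive part of $\wedge^{b,a}\p$.
\item[(C2)] $\varphi_{W\oplus W'}=\pm\varphi_W\wedge\varphi_{W'}$.
\item[(C3)] In signature $(1,1)$ it is a multiple of the Kudla--Millson form \cite[Appendix C]{BMM}. Hence $\p'^-\varphi_W$ consists of coboundaries, and the value of $\varphi_W$ at the origin of the Schr\"odinger model is a non-zero multiple of the K\"ahler form $\Omega$ \cite{KM}.
\end{enumerate}
By (C2) and (C3), $\p'^-\varphi_W$ consists of coboundaries for every $W$. Indeed each root vector in $\p'^-$ acts on a single factor of signature $(1,1)$.

\subsection{}
Take $\varphi_W$ at $v_1$, the vacuum at the other real places, and any vector $\phi$ at the finite places. For $h\in\U(W)(\A)$ the resulting theta series $\theta(h,\phi)$ is a closed form on some $S_K(V)$. Let $\Theta(W,\beta)\subset H^{a+b}(V)$ be the span of these classes, and put
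$$\T(V)=\sum_{W,\beta}\Theta(W,\beta).$$
These spaces are stable under $G(\A_f)$, hence under traces from one level to another. Write $L$ for cup product with $\Omega$, and $\mathbb H$ for the hyperbolic plane.

\begin{lem}\label{const}
If $W=W_0\oplus\mathbb H^t$ with $t\geq1$, the constant term of $h\mapsto[\theta(h,\phi)]$ along the corresponding maximal parabolic subgroup takes its values in $L^t\Theta(W_0,\beta)$. Moreover $L\,\Theta(W_0,\beta)\subset\Theta(W_0\oplus\mathbb H,\beta)$.
\end{lem}

\begin{proof}
In the mixed model the theta series is a sum over $x\in V^t$ of theta series for $W_0$. Integration over the centre of the unipotent radical retains the $x$ with zero Gram matrix. As $V$ is anisotropic, only $x=0$ remains. This term is invariant under the unipotent radical, and $\GL_t$ acts on it by a character. We may choose the maximal compact subgroup at infinity to be adapted to the decomposition of $W$; it acts on our Archimedean vector by a character. The first assertion now follows from the Iwasawa decomposition, (C2) and (C3). Taking $W=\mathbb H$ shows that $\Omega\in\Theta(\mathbb H,1)$, and (C2) gives the second assertion.
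\end{proof}

\begin{prop}\label{T}
Let $p\ge2$.
\begin{enumerate}
\item $\T(V)$ is the subalgebra generated by $H^0$ and $H^1$. If $p\ge3$ it contains $H^{1,1}$.
\item If $V'\subset V$ is standard of dimension at least $3$ and $\iota$ is an associated special map, then $\iota_*\T(V')\subset\T(V)$.
\item For $2\le j\le p-2$, the elementary classes of degree $2j$ are exactly the classes in $\T^{2j}(V)$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) By (C2), $\T(V)$ is an algebra. For $W=0$ the theta series are the characters of $G(F)\backslash G(\A)$ which factor through $\det$ and are trivial at infinity, and these span $H^0$. The main theorems of \cite[\S\S7 and 9]{BMM} state that the primitive cohomology of bidegree $(b,a)$ is spanned by integrals of the forms $\theta(h,\phi)$ against automorphic forms on the groups $\U(W)$, whenever $3(a+b)+|a-b|<2(p+1)$. Thus $H^1\subset\T(V)$. Since $\Omega\in\T(V)$, also $H^{1,1}\subset\T(V)$ if $p\ge3$.

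Conversely, adapt the Fock models to an orthogonal basis of $W$ over $E$. By (C2), each $\theta(1,\phi)$ with $W\ne0$ is a sum of products of one-forms. For $\gamma\in\U(W)(F)$ we have $\theta(\gamma_\infty,\phi)=\theta(1,\omega(\gamma_f^{-1})\phi)$. The elements $\gamma_\infty$ are dense in $\U(W)(F_\infty)$, and for fixed $\phi$ the classes $[\theta(h_\infty,\phi)]$ vary continuously in a finite-dimensional space. So they all lie in the algebra generated by $H^1$. Finally $h_f$ can be absorbed into $\phi$.

(2) By translation and induction we may assume that $V=V'\oplus D$ with $\dim D=1$, and that $\iota$ is induced by the inclusion. The restriction of $\varphi_W$ to the smaller ball is the corresponding cocycle for $V'$ tensored with the vacuum for $D$. Hence $\theta(h,\phi'\otimes\phi_D)$ restricts to $\theta(h,\phi')$ times a scalar theta value, which is non-zero for a suitable $\phi_D$. Restriction $\T(V)\to\T(V')$ is therefore onto. So a given $x\in\T(V')$ equals $\iota_1^*y$ with $y\in\T(V)$, where $\iota_1$ is the special map at a deeper level. Then $\iota_*x$ is a multiple of the trace of $y\cup\iota_{1*}(1)$. The class $\iota_{1*}(1)$ is a divisor class and $p\ge3$, so it lies in $\T(V)$.

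(3) By (1), each class of $\T(V)$ is the trace of a polynomial in classes of degree one on congruence covers, so it is elementary. Conversely, let $\iota_*x$ be as in the definition, of degree $2j\le2p-4$. Then either $\dim S'\ge3$, or $\dim S'=2$ and $x$ has degree zero. In both cases $x\in\T(V')$ by (1), and we apply (2).
\end{proof}

\section{The Lefschetz decomposition of theta classes}\label{s5}

Fix a Witt tower and a character $\beta$, and let $\Theta^\bullet$ be the sum of the spaces $\Theta(W,\beta)$ for $W$ in the tower. It is stable under $L$ by Lemma \ref{const}. We identify classes with harmonic forms and write $\langle\,,\rangle$ for the Petersson product.

\begin{prop}\label{key}
Let $\eta$ be a primitive harmonic form of degree $i$, belonging to an irreducible automorphic representation $\pi$. If $\eta$ is orthogonal to $\Theta^i$, then $L^r\eta$ is orthogonal to $\Theta^{i+2r}$ for every $r\ge0$.
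\end{prop}

\begin{proof}
We use induction on $r$. Let $r>0$, let $W$ in the tower have dimension $i+2r$, and suppose that the automorphic form
$$\Phi(h)=\langle\theta(h,\phi),L^r\eta\rangle\qquad(h\in\U(W)(\A))$$
is non-zero. Then $\eta$ has bidegree $(b-r,a-r)$.

For any class $x$, the product $\langle L^tx,L^r\eta\rangle$ is a multiple of $\langle x,L^{r-t}\eta\rangle$ if $t\le r$, and is zero if $t>r$. By Lemma \ref{const} and the induction hypothesis, $\Phi$ is therefore a cusp form. Choose an irreducible cuspidal representation $\sigma$ onto which it projects non-trivially. Integrating the theta kernel against $\bar\pi\otimes\bar\sigma$ shows that $\pi_{v_1}\otimes\sigma_{v_1}$ is a quotient of $\mathcal P$.

Define the degree of a type of either maximal compact subgroup to be the least degree in which it occurs in $\mathcal P$. By Howe's theory of joint harmonics \cite[\S\S3--4]{Ho}, the minimal degree of a type of $\pi_{v_1}$ equals that of a type of $\sigma_{v_1}$. We compute both sides.

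Let $W'\subset W_{v_1}$ have signature $(a-r,b-r)$. Its Fock space embeds in $\mathcal P$, equivariantly for $\U(p)\times\U(1)$. By (C1) for $W'$, the type of $\pi_{v_1}$ which carries $\eta$ occurs there in degree $i$. So the minimal degree is at most $i$.

On the other hand $\p'^-$ kills $\Phi$, because it maps $\varphi_W$ to coboundaries. So $\sigma_{v_1}$ is a lowest weight module, and by (C1) its lowest $Z$-weight corresponds to $\deg_+-\deg_-=i+2r$. Wherever a type of $\sigma_{v_1}$ occurs in $\mathcal P$, we thus have $\deg_+-\deg_-\ge i+2r$. So the minimal degree is at least $i+2r$. This contradicts $r>0$.
\end{proof}

\subsection{Proof of Theorem \ref{lef}}
Let $Q^i$ be the projection of $\Theta^i$ to the primitive cohomology. Its orthogonal complement in the primitive cohomology is bigraded and stable under $G(\A_f)$. It is therefore spanned by forms $\eta$ as in Proposition \ref{key}, and we obtain
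$$\Theta^\bullet\subset\bigoplus_{i,r}L^rQ^i.$$
We claim that $Q^i\subset\Theta^i$, so that equality holds. The non-primitive components of a class in $\Theta^i$ lie in the spaces $L^rQ^{i-2r}$ with $r>0$. By induction on $i$ they belong to $\Theta^i$, and hence so does the primitive component.

Summing over all towers and characters gives the assertion for $\T(V)$, which is the algebra generated by $H^0$ and $H^1$. The ring of special cycles is $\Theta^\bullet$ for the split tower and $\beta=1$, by the Fourier expansion of Kudla and Millson \cite{KM}, \cite[\S8]{BMM}. Both rings are bigraded and stable under complex conjugation. Being stable under the Lefschetz decomposition, they are stable under the Hodge star operator. So the intersection pairing on them is non-degenerate. \qed

\part{Automorphic forms}

\section{Construction of the representation}\label{s6}

\subsection{The inner product formula}
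We use Rallis' formula in two forms. In both, $\Sigma$ is a sufficiently large finite set of places.

\smallskip
(R1) Let $V',V$ be anisotropic with $k=\dim V-\dim V'>0$, and let $\pi'$ be an automorphic representation of $G'$. Assume that the local integrals below converge absolutely, and that the $L$-value is finite. Then for factorizable data
$$\|\theta(\phi,f)\|^2=C\,L^\Sigma(\tfrac{k+1}2,\pi'\times\alpha^{-1})\prod_{v\in\Sigma}\int_{G'(F_v)}\langle\omega_v(g)\phi_v,\phi_v\rangle\overline{\langle gf_v,f_v\rangle}\,dg,$$
with $C\neq0$. The local integrals are doubling zeta integrals at $s=k/2$. At a finite place the integral is non-zero for some data if and only if the local theta lift is non-zero. See \cite{I2} and \cite[\S11]{GQT}.

\smallskip
(R2) Let $\pi$ be a cuspidal representation of $G$. Suppose that its first non-zero theta lift in some Witt tower is to $\U(W)$, with $\dim W<\dim V$. Then some global doubling zeta integral for $\pi\times\beta^{-1}$, with a holomorphic section, has a pole at $s=(\dim V-\dim W)/2$. See \cite{I1,Ya} and the introduction of \cite{GQT}. For real $s>0$ this integral is $L^\Sigma(s+\frac12,\pi\times\beta^{-1})$ times the local integrals at $\Sigma$, up to a holomorphic non-vanishing factor.

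\begin{lem}\label{char}
\begin{enumerate}
\item For every integer $t$ there are Hecke characters of type $t$. Their components at all non-split finite places may be prescribed, provided that they restrict to $\epsilon_{E_v/F_v}^t$ and that almost all are unramified.
\item For odd $t$ there is a character $\alpha$ of type $t$ with $L(\frac12,\alpha)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Extend $\epsilon_{E/F}^t$ to a unitary Hecke character of $E$. Via $x\mapsto x/\bar x$, any two extensions differ by a character of $\U(1)(F)\backslash\U(1)(\A)$. The product of the groups $\U(1)(F_v)$ over all non-split places, including the infinite ones, is compact and embeds in this quotient. Each of its characters therefore extends.

(2) Since $\alpha(\bar x)=\alpha(x)^{-1}$, the functional equation relates $L(s,\alpha)$ to $L(1-s,\alpha)$. Compute its sign with the additive character $\psi(\mathrm{Tr}_{E/F}\,\delta x)$. Each split place of $F$ contributes $1$. At an unramified inert place, the local sign changes with the parity of the conductor of $\alpha_v$ \cite[Proposition 3.1]{GGP}. By (1) we can change this conductor from $0$ to $1$ at a single inert place, leaving all other non-split components fixed. So the sign $-1$ occurs.
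\end{proof}

\begin{prop}\label{step}
Let $V'\subset V$ be standard, with $\dim V-\dim V'=k>0$. Let $\alpha,\beta$ have types $-\dim V$ and $-\dim V'$. Let $\pi'$ be an automorphic representation of $G'$ which is $A(a,0)$ at $v_1$ and trivial at the other real places. Assume that:
\begin{enumerate}
\item[(a)] all $\pi'_v$ have exponents at most $(k-1)/2$;
\item[(b)] the local theta lifts at the finite places are non-zero;
\item[(c)] $L^\Sigma(\frac{k+1}2,\pi'\times\alpha^{-1})$ is finite and non-zero.
\end{enumerate}
Then the theta lift of $\pi'$ has an irreducible constituent which is $A(a,k)$ at $v_1$ and trivial at the other real places.
\end{prop}

\begin{proof}
By (a) and \S\ref{exp} the local integrals in (R1) converge. At a real place $v\ne v_1$ take the vacuum, which is invariant under both groups. At $v_1$ take the vectors of Lemma \ref{arch}; the integral is then positive. By (b), (c) and (R1) we obtain a non-zero lift which has type $V(a,k)$ at $v_1$ and is invariant at the other real places. Choose a constituent onto which it projects non-trivially.

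Before twisting, the correspondence of infinitesimal characters \cite{Pr} adjoins the entries $\frac{k-1}2,\dots,\frac{1-k}2$. Write $m=\dim V$, $m'=\dim V'$, and $\rho_m=(\frac{m-1}2,\dots,\frac{1-m}2)$. Adjoining these entries to $\rho_{m'}+\frac m2$ gives $\rho_m+\frac{m'}2$. So our constituent has the infinitesimal character of the trivial representation at $v_1$. By \S\ref{coh} it is $A(a,k)$.
\end{proof}

\subsection{The first lift}
Let $V$, $k$ and $\alpha$ be as in Theorem \ref{general}. Choose standard subspaces $V_0\subset V_1\subset V$ of dimensions $k-1$ and $2k-1$. Put $\alpha_1=\alpha$ and let $\beta_1$ have type $1-k$.

We apply Proposition \ref{step} to the trivial representation of $\U(V_0)$, with the characters $(\alpha_1,\beta_1)$. Its exponents are at most $(k-2)/2$. At the finite places we are in the stable range, so (b) holds. The value in (c) is a product of Hecke $L$-values at points $\ge\frac32$. We obtain a representation which is $A(0,k)$ at $v_1$.

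Let $\pi_1$ be its complex conjugate. It is $A(k,0)$ at $v_1$, where its exponents are at most $(k-2)/2$. By Proposition \ref{padic} and the remark following it, at every finite place it has exponents at most $(k-1)/2$ and parameter
$$\Psi_1=(\alpha_1\beta_1^{-1}\boxtimes R_{k-1})\boxplus(\beta_1^{-1}\boxtimes R_k).$$

\subsection{The second lift}
Let $\beta_2$ have type $1-2k$. Let $\Sigma_0$ be a finite set of non-split finite places, containing those at which any of the data chosen so far is ramified. By Lemma \ref{char} there is a character $\alpha_2$ of type $1-3k$ which differs from $\beta_1^{-1}$ at each place of $\Sigma_0$ and is unramified at the other non-split finite places.

We apply Proposition \ref{step} to $\pi_1$, with the characters $(\alpha_2,\beta_2)$. Condition (a) has been checked. At a place of $\Sigma_0$, the character $\alpha_2$ also differs from $\alpha_1\beta_1^{-1}$, since their restrictions to $F_v^\times$ differ. So Proposition \ref{padic}(2) gives (b) there. At the other finite places (b) holds because the place is split or all the data are unramified.

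The value in (c) is a product of Hecke $L$-values at points $>1$ and of $L^\Sigma(1,\beta_1^{-1}\alpha_2^{-1})$. The latter is finite and non-zero, because the character has type $4k-2\neq0$.

We obtain an automorphic representation $\pi$ of $G$ which is $A(k,k)$ at $v_1$ and trivial at the other real places. By \eqref{par} it has the parameter $\Psi$ of Theorem \ref{general}, with
$$\chi=\alpha_1\beta_1^{-1}\alpha_2^{-1}\beta_2,\qquad\mu=\beta_1^{-1}\alpha_2^{-1}\beta_2,\qquad\nu=\beta_2.$$
These characters have types $0$, $2k-1$ and $1-2k$, and $\chi\mu^{-1}=\alpha$. In particular $\chi$ has finite order. All local components of $\pi$ have exponents at most $(k-1)/2$.

\begin{prop}\label{van}
The theta lift of $\pi$ to $\U(W)$ vanishes for every Hermitian space $W$ of dimension $2k$ and every choice of splitting characters.
\end{prop}

\begin{proof}
Otherwise the first non-zero lift in the tower of $W$ occurs in dimension $2k-2t$, for some $t\ge0$. By (R2) a doubling integral has a pole at $s=\frac{k-1}2+t$. By \S\ref{exp} the local integrals converge for $\mathrm{Re}(s)>\frac{k-2}2$. So $L^\Sigma(s,\pi\times\beta^{-1})$ has a pole at $s=\frac k2+t$, where $\beta$ is trivial on $\A^\times$. This function equals
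$$\prod_{i=1}^{k-1}L^\Sigma(s+\tfrac k2-i,\chi\beta^{-1})\ \prod_{i=1}^{k}L^\Sigma(s+\tfrac{k+1}2-i,\mu\beta^{-1})\,L^\Sigma(s+\tfrac{k+1}2-i,\nu\beta^{-1}).$$
The characters $\mu\beta^{-1}$ and $\nu\beta^{-1}$ restrict to $\epsilon_{E/F}$, so the second product is entire. On $[\frac k2,\infty[$ the first product has a pole only if $\beta=\chi$. That pole is simple and lies at $s=\frac k2$. But at this point the second product contains the factor
$$L^\Sigma(\tfrac12,\mu\chi^{-1})=L^\Sigma(\tfrac12,\alpha^{-1})=0.$$
Here we used that $L(s,\alpha^{-1})=L(s,\alpha)$. So there is no pole, a contradiction.
\end{proof}

\section{Applications}\label{s7}

\subsection{The congruence relation}
We keep $\pi$ as above, with $p=3k-2$, and fix a neat level $K$ at which it has invariant vectors. Let $M\subset H^{2k}(S_K(V),\Q)$ be the rational subspace whose complexification is the sum of the eigenspaces of the unramified Hecke algebra for $\pi$ and its Galois conjugates. It is cut out by an algebraic correspondence.

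We use the following form of the Eichler--Shimura relation. There is a Galois number field $E'\supset E$, over which $S_K(V)$ and its Hecke correspondences are defined, with this property. For almost all primes $q$ which split completely in $E'$, each eigenvalue of a Frobenius element above $q$ on the eigenspace of $\pi$ has the form $q^{p/2}\lambda^{\pm1}$, where $\lambda$ is a Satake parameter of $\pi$ at a place of $E$ above $q$. This is the congruence relation at split primes (\cite{We,Lee}, \cite[Theorem III]{DHKZ}), applied to the PEL Shimura variety of \cite[\S3]{RSZ}. That variety is the product of $S_K(V)$ with the Shimura variety of a torus.

\begin{prop}\label{hodge}
Every class in $M$ is a Hodge class, and a Tate class for every $\ell$.
\end{prop}

\begin{proof}
The two blocks of length $k$ in $\Psi$ give possible eigenvalues of absolute value $q^{p/2+i}$ with $i\in\frac{k-1}2+\mathbb Z$. As $p=3k-2$, this exponent is not an integer. Deligne's purity theorem excludes these eigenvalues from $H^{2k}$. Only the block $\chi\boxtimes R_{k-1}$ remains.

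Let $N$ be the order of $\chi$. On $M_\ell=M\otimes\Q_\ell(k)$, the eigenvalues of the Frobenius elements above are therefore $N$-th roots of unity. By Chebotarev's theorem the same holds for every element of $\mathrm{Gal}(\overline\Q/E')$. After enlarging $E'$, the Zariski closure of the image of Galois is thus a unipotent group $U$.

It follows that all Hodge--Tate weights of $M_\ell$ are zero. Faltings' comparison theorem \cite{Fa} is compatible with algebraic correspondences, so $M$ has Hodge type $(k,k)$.

By Sen's theorem \cite{Se}, the inertia groups above $\ell$ have finite image in $U$, hence trivial image. If $U\neq1$, a quotient $U\to\mathbb G_a$ yields a $\mathbb Z_\ell$-extension of $E'$ unramified above $\ell$, and so unramified everywhere. This contradicts the finiteness of the class group. Hence Galois acts trivially on $M_\ell$.
\end{proof}

\subsection{Proof of Theorem \ref{general}}\label{pf}
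Let $\eta\ne0$ be a harmonic form of degree $2k$ belonging to $\pi$. It has bidegree $(k,k)$. For $\dim W=2k$, the function $h\mapsto\langle\theta(h,\phi),\eta\rangle$ is a sum of theta lifts of vectors of $\pi$. It vanishes by Proposition \ref{van}. So $\eta$ is orthogonal to $\T^{2k}(V)$ for the Petersson product.

By Theorem \ref{lef}, $\T(V)$ is stable under conjugation and the Hodge star. Hence $\eta$ has zero intersection number with every class of $\T(V)$. By Proposition \ref{T}(3) it is exceptional. Proposition \ref{hodge} gives the remaining assertion. \qed

\subsection{Proof of Theorem \ref{main}}
Let $k$ be the least integer $>(p+1)/3$. The hypothesis on $j$ reads $k\le j\le p-k$. In particular $k\ge2$ and $2k\le p\le3k-2$. Embed $V$ in a standard space $\widetilde V$ of dimension $3k-1$. By Lemma \ref{char}(2) we may apply Theorem \ref{general} to $\widetilde V$.

The algebra $\T(\widetilde V)$ is generated by $H^0$ and $H^1$, so its annihilator for the intersection pairing is defined over $\Q$. By \S\ref{pf} this annihilator meets $M\otimes\C$ non-trivially. It therefore contains a non-zero class $\tilde c\in M$.

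Since $2k\le p$, Venkataramana's Lefschetz theorem \cite{Ve} provides a congruence quotient $S$ attached to $V$ and a special map $\iota:S\to S_K(\widetilde V)$ with $\iota^*\tilde c\neq0$. Normalize $\Omega$ to be the canonical class, and put
$$c=L^{j-k}\iota^*\tilde c.$$
This class is non-zero by hard Lefschetz, since $j-k\le p-2k$. It is a Hodge class, and a Tate class for every $\ell$, because $\tilde c$ is.

Let $x$ be an elementary class of degree $2(p-j)$ on $S$. By Proposition \ref{T} we have $x\in\T(V)$ and $\iota_*(L^{j-k}x)\in\T(\widetilde V)$. Hence
$$\int_Sc\cup x=\int\tilde c\cup\iota_*(L^{j-k}x)=0.$$
So $c$ is exceptional. Finally, the intersection pairing on $\T(V)$ is non-degenerate by Theorem \ref{lef}. Thus $c\notin\T(V)$, and by Proposition \ref{T}(3) the class $c$ is not elementary at any level. \qed

\subsection{Proof of Corollary \ref{cor}}
For even $p\ge4$, Theorem \ref{main} applies with $j=p/2$. Only subvarieties of dimension at least $p/2$ can meet $c$ non-trivially. So it is enough to show that a closed totally geodesic complex subvariety of such a dimension is the image of a special map.

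It is the image of the ball of a subspace $Y\subset V\otimes_E\C$ with $\dim Y>\frac12\dim V$. The stabilizer of $Y$ in $\Gamma$ acts cocompactly on that ball, so it acts irreducibly on $Y$ by Borel's density theorem. For $\tau\in\mathrm{Aut}(\C/E)$, the subspace $\tau(Y)$ is stable under the same group and has the same dimension. It meets $Y$ non-trivially, so $\tau(Y)=Y$. Hence $Y$ is defined over $E$ and comes from a standard subspace of $V$. \qed

\begin{thebibliography}{99}

\bibitem{BMM} N. Bergeron, J. Millson, C. Moeglin, \emph{The Hodge conjecture and arithmetic quotients of complex balls}, Acta Math. 216 (2016), 1--125.

\bibitem{BMM2} N. Bergeron, J. Millson, C. Moeglin, \emph{Hodge type theorems for arithmetic manifolds associated to orthogonal groups}, arXiv:1110.3049.

\bibitem{BW} A. Borel, N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., AMS, 2000.

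\bibitem{DHKZ} P. Daniels, P. van Hoften, D. Kim, M. Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties}, arXiv:2408.01348.

\bibitem{Fa} G. Faltings, \emph{$p$-adic Hodge theory}, J. Amer. Math. Soc. 1 (1988).

\bibitem{GGP} W. T. Gan, B. Gross, D. Prasad, \emph{Restrictions of representations of classical groups: examples}, Ast\'erisque 346 (2012).

\bibitem{GI} W. T. Gan, A. Ichino, \emph{Formal degrees and local theta correspondence}, Invent. Math. 195 (2014).

\bibitem{GQT} W. T. Gan, Y. Qiu, S. Takeda, \emph{The regularized Siegel--Weil formula (the second term identity) and the Rallis inner product formula}, Invent. Math. 198 (2014).

\bibitem{GR} S. Gelbart, J. Rogawski, \emph{$L$-functions and Fourier--Jacobi coefficients for the unitary group $\U(3)$}, Invent. Math. 105 (1991).

\bibitem{Ho} R. Howe, \emph{Transcending classical invariant theory}, J. Amer. Math. Soc. 2 (1989).

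\bibitem{I1} A. Ichino, \emph{A regularized Siegel--Weil formula for unitary groups}, Math. Z. 247 (2004).

\bibitem{I2} A. Ichino, \emph{On the Siegel--Weil formula for unitary groups}, Math. Z. 255 (2007).

\bibitem{IP} A. Ichino, K. Prasanna, \emph{Hodge classes and the Jacquet--Langlands correspondence}, arXiv:1806.10563.

\bibitem{KV} M. Kashiwara, M. Vergne, \emph{On the Segal--Shale--Weil representations and harmonic polynomials}, Invent. Math. 44 (1978).

\bibitem{K1} S. Kudla, \emph{On the local theta-correspondence}, Invent. Math. 83 (1986).

\bibitem{K2} S. Kudla, \emph{On the subring of special cycles}, arXiv:2001.09068.

\bibitem{KM} S. Kudla, J. Millson, \emph{Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables}, Publ. Math. IH\'ES 71 (1990).

\bibitem{LR} E. Lapid, S. Rallis, \emph{On the local factors of representations of classical groups}, in Automorphic representations, $L$-functions and applications, de Gruyter, 2005.

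\bibitem{Lee} S. Y. Lee, \emph{Eichler--Shimura relations for Shimura varieties of Hodge type}, arXiv:2006.11745.

\bibitem{Liu} Y. Liu, \emph{Fourier--Jacobi cycles and arithmetic relative trace formula}, Camb. J. Math. 9 (2021).

\bibitem{Mi} A. M\'inguez, \emph{Correspondance de Howe explicite: paires duales de type II}, Ann. Sci. \'ENS 41 (2008).

\bibitem{MVW} C. Moeglin, M.-F. Vign\'eras, J.-L. Waldspurger, \emph{Correspondances de Howe sur un corps $p$-adique}, Lecture Notes in Math. 1291, Springer, 1987.

\bibitem{OAI} OpenAI, \emph{The rational Hodge conjecture for CM abelian varieties}, preprint, 2026.

\bibitem{Pr} T. Przebinda, \emph{The duality correspondence of infinitesimal characters}, Colloq. Math. 70 (1996).

\bibitem{RSZ} M. Rapoport, B. Smithling, W. Zhang, \emph{Arithmetic diagonal cycles on unitary Shimura varieties}, Compos. Math. 156 (2020).

\bibitem{Se} S. Sen, \emph{Lie algebras of Galois groups arising from Hodge--Tate modules}, Ann. of Math. 97 (1973).

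\bibitem{St} M. Stover, \emph{Cohomological nonvanishing for algebraic fundamental groups of ball quotients}, arXiv:2508.20847.

\bibitem{SZ} B. Sun, C.-B. Zhu, \emph{Conservation relations for local theta correspondence}, J. Amer. Math. Soc. 28 (2015).

\bibitem{Ve} T. N. Venkataramana, \emph{Cohomology of compact locally symmetric spaces}, Compositio Math. 125 (2001).

\bibitem{We} T. Wedhorn, \emph{Congruence relations on some Shimura varieties}, J. Reine Angew. Math. 524 (2000).

\bibitem{Ya} S. Yamana, \emph{$L$-functions and theta correspondences}, Invent. Math. 196 (2014).

\end{thebibliography}

\end{document}
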